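\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\title[Lower Bounds for Resonances]
{Nearly Optimal Fractal Weyl Lower Bounds for Open Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension at least three, and for every $\ve>0$, we construct Zariski dense convex cocompact hyperbolic manifolds with at least $T^{1+\delta-\ve}$ resonances up to height $T$ within distance $\ve$ of the line $\Re s=\delta/2$. Here $\delta$ is the dimension of the limit set. For convex cocompact subgroups of quaternionic Fuchsian groups we prove the lower bound $T^{2\delta-1/2}$ in a fixed strip.
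\end{abstract}

\maketitle

\section{Introduction}

The non-real zeros of the Selberg zeta function of a closed hyperbolic surface come from eigenvalues of the Laplacian, and Weyl's law counts them. For a convex cocompact manifold these zeros are the quantum resonances \cite{PP}. The classical-quantum correspondence of Dyatlov, Faure, and Guillarmou \cite{DFG} was carried over to this setting by Guillarmou, Hilgert, and Weich \cite{GHW} and by Hadfield \cite{Had}. It turns quantum resonances into Ruelle resonances of the geodesic flow, but it does not say how many there are of either kind. That is the question studied here.

To fix notation, let $X=\Gamma\backslash\Hy^{n+1}$ be an oriented convex cocompact hyperbolic manifold of infinite volume, and let $\delta$ be the Hausdorff dimension of the limit set of $\Gamma$. On the classical side, let $A$ generate the geodesic flow. Ruelle resonances are the poles of the continuation of $(A+\lambda)^{-1}$ \cite{DG}. On the quantum side, resonances are the poles of the continuation of $(\Delta-s(n-s))^{-1}$ \cite{MM}. By \cite{GHW,Had}, a non-real quantum resonance $s$ gives a Ruelle resonance $\lambda=s-n$ of at least the same multiplicity. Every lower bound below therefore holds for both kinds, and we state only the quantum version. Counting with multiplicity, put
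\[
N(\sigma,T):=\#\{\text{resonances } s:\ \Re s>\sigma,\ 0<\Im s<T\}.
\]

The fractal Weyl upper bound is
\begin{equation}\label{eq:upper}
N(\sigma,T)=O(T^{1+\delta}).
\end{equation}
It is due to Zworski for surfaces \cite{Z99}, to Guillop\'e, Lin, and Zworski for Schottky groups \cite{GLZ}, and to Datchev and Dyatlov in general \cite{DD}. Two conjectures describe the expected picture. The fractal Weyl conjecture \cite{LSZ,Z17} says that the exponent $1+\delta$ is attained. The conjecture of Jakobson and Naud \cite{JN12}, made for surfaces, says that $\delta/2$ is the infimum of those $\sigma$ for which $N(\sigma,T)$ is bounded. Upper bounds in both problems have been improved repeatedly; see \cite{BD,Dya} and, more recently, \cite{CD,Cun,Soa}.

Much less is known from below. The exponent $1+\delta$ is attained when the limit set is a round sphere, where $\delta$ is an integer, and a fractal law holds in an exactly solvable quantum map \cite{NZ}. For hyperbolic manifolds with a fractal limit set, the trace formula gives $T^{1-\ve}$ resonances, along a sequence of $T$, in a strip which widens as $\ve\to0$ \cite{GZ,Per}. For subgroups of arithmetic Fuchsian groups with $\delta>3/4$, Jakobson and Naud \cite{JN10} find a sequence of unit discs in a logarithmic region, each containing $T^{2\delta-3/2-\ve}$ resonances. We know of no earlier bound $N(\sigma,T)\ge T^{1+c}$ with $c>0$ for any Zariski dense $\Gamma$.

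Our main result comes within $\ve$ of the conjectured exponent and of the conjectured line at the same time.

\begin{theorem}\label{thm:main}
Let $1\le k<n$ be integers and let $\ve>0$. There is a convex cocompact manifold $\Gamma\backslash\Hy^{n+1}$, with $\Gamma$ Zariski dense and $k<\delta<k+\ve$, such that for all sufficiently large $T$
\begin{equation}\label{eq:main}
T^{1+\delta-\ve}\le
\#\left\{\text{resonances } s:\ \left|\Re s-\tfrac\delta2\right|<\ve,\ 0<\Im s<T\right\}
\le CT^{1+\delta}.
\end{equation}
\end{theorem}

The examples belong to explicit families. Let $Y=\Gamma_0\backslash\Hy^{k+1}$ be any closed oriented hyperbolic manifold, and let $\Gamma_0$ act on $\Hy^{n+1}$. Let $\Gamma_1$ be any non-trivial convex cocompact group of isometries of $\Hy^{n+1}$ whose limit set has dimension $\delta_1<k/2$. Placing the two groups at a large distance $\tau$ from each other gives a convex cocompact free product $\Gamma_\tau$, defined in Section~\ref{sec:quotients}. Write $\delta_\tau$ and $N_\tau$ for its dimension and counting function.

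\begin{theorem}\label{thm:family}
For $\tau_0$ sufficiently large the following hold.
\begin{enumerate}
\item For almost every $\tau>\tau_0$ and every $\sigma<k/2$,
\[
\limsup_{T\to\infty}T^{-k-1}N_\tau(\sigma,T)>0.
\]
\item Given $\ve>0$ there is $\tau_\ve\ge\tau_0$ such that $k<\delta_\tau<k+\ve$ for $\tau>\tau_\ve$. In every open subinterval of $(\tau_\ve,\infty)$, the parameters for which \eqref{eq:main} holds for all large $T$ form a set of Hausdorff dimension one.
\end{enumerate}
\end{theorem}

These results require dimension at least three. For surfaces we obtain a power gain from arithmetic.

\begin{theorem}\label{thm:surfaces}
Let $\Gamma$ be a convex cocompact subgroup of infinite index in a Fuchsian group derived from a quaternion algebra, with $\delta>1/2$. Let $g\le1/2$ be such that only finitely many resonances satisfy $\Re s>g$. Then for every $\sigma<\frac\delta2-\frac14$ there is $c>0$ such that, for all large $T$,
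\[
N(\sigma,T)\ge c\,T^{2\delta+\frac12-2g}\ge c\,T^{2\delta-\frac12}.
\]
\end{theorem}

One may always take $g<1/2$ by \cite{BD}, so the exponent exceeds one when $\delta\ge3/4$. If the Jakobson--Naud conjecture holds, it becomes $\delta+\frac12-\ve$.

We do not prove the fractal Weyl conjecture. In Theorem~\ref{thm:main} the manifold depends on $\ve$, and $\delta$ is close to an integer. The theorem does show that, among Zariski dense groups, neither the exponent $1+\delta$ nor the abscissa $\delta/2$ can be lowered by a fixed amount.

Here is the idea behind Theorem~\ref{thm:family}. The zeta function of $\Gamma_\tau$ factors as $Z_0Z_1\det(1-\cL)$, where $Z_j$ belongs to $\Gamma_j$ and the transfer operator $\cL$ accounts for geodesics passing between the two factors. By Weyl's law, $Z_0$ has about $T^{k+1}$ zeros on $\Re s=k/2$. The determinant may have poles at these zeros, and for real $\tau$ we have no bound making $\cL$ small at high frequency. However, every geodesic counted by $\cL$ lengthens as $\tau$ grows. Giving $\tau$ a negative imaginary part therefore damps all of them at once, and the determinant tends to one. To return to real $\tau$ we use a holomorphic disc in the variables $(s,\tau)$. Part of its boundary lies over real parameters with few resonances, and the rest lies where the Euler product converges. The maximum principle shows that the first part cannot be too large.

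Two features of the problem shape the argument. First, the known upper bounds exceed $T^{k+1}$ by a power, so Jensen's inequality in $\tau$ alone yields only a polynomially small set of good parameters. The disc removes this loss. Second, the good set depends on $T$, and a separate construction is needed to find parameters which work for every $T$.

Subharmonicity in a parameter is a method of Herman \cite{Her}. It was brought to resonances by Christiansen \cite{Chr}, and used in \cite{BCHP} to count resonances in discs for generic metric perturbations of hyperbolic manifolds. Our disc is a form of the boundary cross theorem of Gonchar \cite{Gon}. The determinant estimates follow \cite{Rue,GLZ}. The use of arithmetic traces in Theorem~\ref{thm:surfaces} goes back to Selberg, see \cite{LS,JN10}; we replace their mean square argument by a single oscillating test function.

Section~\ref{sec:quotients} states the facts we quote and defines $\Gamma_\tau$. Section~\ref{sec:poincare} continues the Poincar\'e series of $\Gamma_0$ with bounds. Section~\ref{sec:transfer} constructs the zeta function for complex $\tau$. Section~\ref{sec:averages} contains the disc argument. Theorems~\ref{thm:main} and~\ref{thm:family} are proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:surfaces} in Section~\ref{sec:surfaces}.

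\section{Convex Cocompact Quotients}\label{sec:quotients}

\subsection{The Selberg zeta function}
All groups are torsion free and preserve orientation. For $\gamma\ne1$, let $\ell_\gamma$ be the translation length and let $P_\gamma$ be the derivative of $\gamma$ at its attracting fixed point in $\partial\Hy^{n+1}$. Summing over primitive conjugacy classes, define
\begin{equation}\label{eq:zeta}
Z(s):=\exp\Big(-\sum_\gamma\sum_{m\ge1}\frac1m\,
\frac{e^{-sm\ell_\gamma}}{\det(1-P_\gamma^m)}\Big).
\end{equation}
The series has abscissa of convergence $\delta$. The function $Z$ extends to a quotient of entire functions of finite order. Off the real axis it is holomorphic, and its zeros there are the resonances, with multiplicity \cite{PP,BO,Gui}. Non-real resonances satisfy $\Re s<n/2$.

Besides \eqref{eq:upper} we use Dyatlov's density bound \cite{Dya}: for $\sigma<\delta$ and $\ve>0$,
\begin{equation}\label{eq:density}
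N(\sigma,T)=O\big(T^{1+2(\delta-\sigma)+\ve}\big).
\end{equation}

\subsection{The two factors}
Identify $\partial\Hy^{n+1}$ with $\R^n\cup\{\infty\}$. Embed $\mathrm{SO}_0(1,k+1)$ in $\mathrm{SO}_0(1,n+1)$ in the standard way, so that the limit set of $\Gamma_0$ is the unit sphere of $\R^{k+1}\subset\R^n$. Conjugate $\Gamma_1$ so that its limit set avoids $\infty$. Let $Z_0$ and $Z_1$ be the zeta functions of these groups acting on $\Hy^{n+1}$.

If $Z_Y$ is the zeta function of the closed manifold $Y$, then \eqref{eq:zeta} gives
\[
Z_0(s)=\prod_{\alpha\in\N_0^{n-k}}Z_Y(s+|\alpha|).
\]
Write the eigenvalues of $\Delta_Y$ as $k^2/4+r_l^2$. The zeros of $Z_0$ in the upper half-plane form the set
\[
\cP:=\{\tfrac k2-j+ir_l:\ j\in\N_0,\ r_l>0\}.
\]
On $\Re s=k/2$ their orders are the multiplicities of the eigenvalues. Weyl's law states that $\#\{l:0<r_l<T\}\sim c_YT^{k+1}$ with $c_Y>0$.

\subsection{Free products}
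Let $B(a)\subset\R^n$ and $B_\C(a)\subset\C^n$ be the open balls of radius $a$ about the origin. Choose $R$ so large that $B(R)$ contains both limit sets, and that every $\gamma\ne1$ in $\Gamma_0\cup\Gamma_1$ maps the complement of $B(R)$ into $B(R)$. Put
\[
J(x):=\frac{x}{|x|^2},\qquad J_\tau(x):=J(e^{-\tau}x),\qquad
\Gamma_\tau:=\langle\Gamma_0,\,J_\tau\Gamma_1J_\tau\rangle .
\]
The map $J_\tau$ is the inversion in the sphere of radius $e^{\tau/2}$. When $e^{\tau/2}>R$, Klein's combination theorem shows that $\Gamma_\tau$ is convex cocompact and is the free product of the two subgroups.

An element $\gamma\neq1$ of $\Gamma_0\cup\Gamma_1$ has the form $\gamma(x)=b_\gamma+q_\gamma O_\gamma J(x-a_\gamma)$, with $O_\gamma$ orthogonal and $q_\gamma>0$. The points $a_\gamma=\gamma^{-1}\infty$ and $b_\gamma=\gamma\infty$ lie in $B(R)$, and $q_\gamma$ is comparable to $e^{-d(o,\gamma o)}$ for fixed $o\in\Hy^{n+1}$. Hence the series
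\[
S_j(\sigma):=\sum_{\gamma\in\Gamma_j\setminus\{1\}}q_\gamma^\sigma
\]
converges for $\sigma>k$ when $j=0$, and for $\sigma>\delta_1$ when $j=1$. Since $Y$ is closed, $S_0(\sigma)\to\infty$ as $\sigma\downarrow k$.

With $Q_\gamma(x):=1-2a_\gamma\cdot x+|a_\gamma|^2\,x\cdot x$, a direct calculation gives
\begin{equation}\label{eq:branches}
\gamma J(x)=b_\gamma+q_\gamma O_\gamma\frac{x-(x\cdot x)a_\gamma}{Q_\gamma(x)},
\qquad |(\gamma J)'(x)|=\frac{q_\gamma}{Q_\gamma(x)}.
\end{equation}
The right-hand sides are holomorphic on a ball $B_\C(r)$ independent of $\gamma$. For small $r$, the map $\gamma J$ sends this ball into $B_\C(2R)$, and $|\log Q_\gamma(x)|\le C|x|$ on it.

\section{Poincar\'e Series}\label{sec:poincare}

For $j=0,1$ and $\Re s>k$, define
\[
K_j(s)f(x):=\sum_{\gamma\in\Gamma_j\setminus\{1\}}q_\gamma^s\,Q_\gamma(x)^{-s}f(\gamma J(x)).
\]
Such series are known to continue meromorphically \cite{BO}. We need bounds at both real and complex points. Let $H^\infty$ denote bounded holomorphic functions, and put
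\[
\Omega:=\{\Re s>\delta_1,\ \Im s>1\},\qquad
W(s):=1+S_1(\Re s)+\dist(s,\cP)^{-k-1}.
\]

\begin{lemma}\label{lem:poincare}
For $R$ large and then $r$ small, $K_0(s)$ and $K_1(s)$ extend holomorphically to $\Omega\setminus\cP$ as operators $H^\infty(B_\C(3R))\to H^\infty(B_\C(r))$. For $\Re s\le k+2$ they satisfy
\begin{align}
\sup_{B(r)}|K_j(s)f|&\le CW(s)\,|s|^{C}\,\|f\|_{C^{2k+2}(B(2R))},\label{eq:real}\\
\sup_{B_\C(r)}|K_j(s)f|&\le CW(s)\,e^{C|s|}\sup_{B_\C(3R)}|f|.\label{eq:complex}
\end{align}
\end{lemma}

\begin{proof}
The series for $K_1$ converges on $\Omega$, and gives both bounds directly. We treat $K_0$ by separating variables.

Use stereographic projection to identify $\R^n\cup\{\infty\}$ with the unit sphere of $\R^{k+1}\times\R^{n-k}$. Write its points as $(y,\varrho\omega)$, where $\omega\in\Sp^{n-k-1}$ and $z=(y,\varrho)$ lies in the closed hemisphere $\{\varrho\ge0\}$ of $\Sp^{k+1}$. Let $x(z,\omega)$ be the corresponding point of $\R^n\cup\{\infty\}$. The open hemisphere, with the round metric divided by $\varrho^2$, is $\Hy^{k+1}$. The group $\Gamma_0$ acts on $z$ and fixes $\omega$. We have $\infty=x(z_0,\omega_0)$ with $z_0=(0,1)$.

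Put $\rho:=\varrho(1+x\cdot x)/2$. The Euclidean metric divided by $\rho^2$ is the product metric of $\Hy^{k+1}\times\Sp^{n-k-1}$. It is preserved by $\Gamma_0$ and by $J$, so $|(\gamma J)'|=(\rho\circ\gamma J)/\rho$.

Choose a smooth function $\theta(z)$ which vanishes near $z_0$ and equals one outside a small closed ball about $z_0$, disjoint from its translates. Enlarge $R$ once and for all so that $x(z,\omega)\in B(R)$ whenever $z\in\supp\theta$. Regarding $\omega$ as a parameter, set
\[
F:=\theta\,\rho^sf(x(z,\omega)),\qquad u:=\sum_{\gamma\in\Gamma_0}F\circ\gamma .
\]
For $\Re s>k$ this defines a function $u$ on $Y$, and $K_0(s)f=\rho^{-s}\,u\circ J$ near $x=0$.

The function $F$ is $\varrho^s$ times a function smooth on the closed hemisphere. The hyperbolic Laplacian satisfies
\[
(\Delta-s(k-s))(\varrho^sv)=\varrho^{s+1}D_sv,
\]
where $D_s$ is a second order operator, polynomial in $s$, with coefficients analytic up to the boundary. Put $\lambda_j:=(s+j)(k-s-j)$. Then
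\[
G:=\prod_{j=0}^{k}(\Delta-\lambda_j)F
\]
is $\varrho^{s+k+1}$ times a smooth function. Thus $g:=\sum_\gamma G\circ\gamma$ converges uniformly for $0\le\Re s\le k+2$, and
\begin{equation}\label{eq:continuation}
u=\prod_{j=0}^{k}(\Delta_Y-\lambda_j)^{-1}g .
\end{equation}
This continues $u$ to $\Omega\setminus\cP$. Indeed,
\[
\tfrac{k^2}4+r_l^2-\lambda_j=(s+j-\tfrac k2-ir_l)(s+j-\tfrac k2+ir_l),
\]
so for $\Im s>1$ each resolvent has $L^2$ norm at most $\max(1,\dist(s,\cP)^{-1})$. Consequently
\[
\|u\|_{H^{2k+2}(Y)}\le CW(s)|s|^C\|g\|_{L^2(Y)}.
\]
For real $\omega$ we have $\sup|g|\le C|s|^C\|f\|_{C^{2k+2}(B(2R))}$. Sobolev embedding gives \eqref{eq:real}.

Now let $\omega$ vary in a small neighbourhood of $\omega_0$ in the complexified sphere. The preceding construction is holomorphic in $(s,\omega)$. It bounds $u$, and each partial product in \eqref{eq:continuation} applied to $g$, in $L^2(Y)$ by the right-hand side of \eqref{eq:complex}. It remains to extend $u$ to complex $z$ near $z_0$.

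In the hyperboloid coordinates $(1,y)/\varrho$, an element $\gamma$ acts by a matrix with $|\gamma_{ij}|\le\gamma_{00}$. Hence, uniformly in $\gamma$ and for complex $z$ near $z_0$,
\[
\gamma z=\gamma z_0+O(|z-z_0|),\qquad
\varrho(\gamma z)/\varrho(\gamma z_0)=1+O(|z-z_0|).
\]
The cutoff vanishes near $z_0$ and equals one near the closure of the rest of its orbit. So $g$ extends holomorphically to a fixed neighbourhood of $z_0$, where it is bounded by $Ce^{C|s|}\sup|f|$.

If $(\Delta-\lambda_j)v=w$, then introducing an extra variable $\xi\in(-1,1)$ gives
\[
(\Delta-\partial_\xi^2)\big(e^{\xi\sqrt{\lambda_j}}v\big)=e^{\xi\sqrt{\lambda_j}}w.
\]
The operator on the left is elliptic, analytic, and independent of $s$. Suppose $w$ is holomorphic on a fixed complex neighbourhood of $z_0$. Interior analytic regularity \cite{MN} then extends $v$ to a smaller fixed neighbourhood, with bound $Ce^{C|s|}(\|v\|_{L^2}+\sup|w|)$. Applying this $k+1$ times proves \eqref{eq:complex}, after decreasing $r$. The extension is holomorphic in $(s,\omega)$ because it is locally bounded and is holomorphic in these variables for real $z$.
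\end{proof}

\section{Transfer Operators}\label{sec:transfer}

\subsection{The zeta function for complex $\tau$}
Let $\mathcal H$ be the Bergman space of $B_\C(4R)$. For complex $\tau$ with large real part, define operators on $\mathcal H$ by
\[
\cL_j(s,\tau)f(x):=e^{-s\tau}\,(K_j(s)f)(e^{-\tau}x),\qquad \cL:=\cL_1\cL_0 .
\]
Each $\cL_j$ maps into $H^\infty(B_\C(8R))$. By Taylor expansion and \eqref{eq:complex}, the singular values of $\cL$ satisfy
\begin{equation}\label{eq:singular}
\mu_l(\cL)\le CW(s)^2\exp\big(C|s|-c\,l^{1/n}\big)
\end{equation}
for $\Re s\le k+2$ and $\tau$ in a compact set. In particular $\cL$ is of trace class. Set
\[
Z(s,\tau):=Z_0(s)Z_1(s)\det(1-\cL(s,\tau)).
\]

\begin{lemma}\label{lem:zeta}
For $\tau_0$ sufficiently large the following hold.
\begin{enumerate}
\item $Z(s,\tau)$ is holomorphic on $\Omega\times\{\Re\tau>\tau_0\}$. For real $\tau$ it is the zeta function of $\Gamma_\tau$. Moreover $\delta_\tau>k$, and $\delta_\tau\to k$ as $\tau\to\infty$.
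\item $\big|\log|Z(s,\tau)|\big|\le C$ when $\Re s\ge k+1$ and $\Im s\,\Im\tau\le1$.
\item Given $\sigma>\delta_1$, we have $\log|Z(s,\tau)|\le C|s|^C$ for $\sigma\le\Re s\le k+1$ and $\Im s\ge2$, locally uniformly in $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
For large $\Re\tau$, each map $x\mapsto\gamma J(e^{-\tau}x)$ sends $B_\C(8R)$ into $B_\C(2R)$ and has derivative of norm at most $1/2$. Consider a word $w=(\gamma_1,\dots,\gamma_{2m})$ of non-trivial elements taken alternately from $\Gamma_0$ and $\Gamma_1$. The composition $\gamma_1J_\tau\cdots\gamma_{2m}J_\tau$ has a unique fixed point in this ball, holomorphic in $\tau$. Let $P_w(\tau)$ be its derivative there. The trace formula for holomorphic contractions \cite{Rue} gives, for $\Re s>k$,
\begin{equation}\label{eq:trace}
\tr\cL^m=\sum_w\frac{e^{-s\ell_w(\tau)}}{\det(1-P_w(\tau))},\qquad
\ell_w(\tau)=2m\tau-\sum_{i=1}^{2m}\log q_{\gamma_i}+e_w(\tau).
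\end{equation}
By \eqref{eq:branches}, $e_w$ is a sum of $2m$ terms $\log Q_{\gamma_i}(e^{-\tau}x_i(\tau))$ with $|x_i(\tau)|<2R$. It is holomorphic, real for real $\tau$, and $O(me^{-\Re\tau})$. By Cauchy's estimate we may assume $|e_w|,|e_w'|\le m$ on $\Re\tau>\tau_0$. Hence $|\Im e_w(\tau)|\le m|\Im\tau|$.

If $\Im s\,\Im\tau\le1$, it follows that $\Im s\,\Im\ell_w\le3m$. With $\sigma=\Re s$ we obtain
\[
|\tr\cL^m|\le2^n\Big(e^{3-2\sigma(\Re\tau-1)}S_0(\sigma)S_1(\sigma)\Big)^m .
\]
For $\sigma\ge k+1$ and $\tau_0$ large this is at most $2^{n-m}$. This proves (2).

Let $\tau$ be real. A non-trivial conjugacy class of the free product either meets one factor, or corresponds to a word $w$ up to rotation by an even number of letters. A primitive class of the second kind with $2m$ letters is represented by $m$ words, and $\ell_w$ is its translation length. Comparing \eqref{eq:trace} with \eqref{eq:zeta} identifies $Z(\cdot,\tau)$ with the zeta function of $\Gamma_\tau$.

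For real $\sigma>k$, the sum in \eqref{eq:trace} lies between constant multiples of
\[
\big(e^{-2\sigma(\tau\pm1)}S_0(\sigma)S_1(\sigma)\big)^m .
\]
For fixed $\tau$, the series \eqref{eq:zeta} therefore diverges when $\sigma$ is close to $k$. For fixed $\sigma>k$, it converges when $\tau$ is large. This gives the claims about $\delta_\tau$.

At a point of $\cP$, the negative Laurent coefficients of $Z(\cdot,\tau)$ are holomorphic in $\tau$. They vanish for real $\tau$, and hence identically. This completes (1).

For (3), remove a disc of radius $c|p|^{-k-2}$ about each $p\in\cP$ with $\Re p>-1$. By Weyl's law the sum of the radii is finite, and it is as small as we wish when $c$ is small. Outside the discs, \eqref{eq:singular} gives $\log|\det(1-\cL)|\le C|s|^{n+1}$. Also $\log|Z_0Z_1|\le C|s|^C$, since these functions have finite order and only real poles. The maximum principle extends the bound into the discs.
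\end{proof}

\subsection{Damping}
We use the following form of the two constants theorem. Suppose $f$ is holomorphic, $|f|\le1$ on $B(a)$, and $|f|\le e^M$ on $B_\C(a)$, where $M\ge0$. Then
\begin{equation}\label{eq:two}
|f(x)|\le e^{CM|\Im x|/a}\qquad\text{for }|x|\le 3a/4.
\end{equation}
For $|\Im x|\ge a/8$ this is trivial. Otherwise, apply the one-variable theorem to $\zeta\mapsto f(\Re x+\zeta\Im x/|\Im x|)$ on the upper half of the disc $|\zeta|<a/4$.

\begin{lemma}\label{lem:damping}
For $\tau_0$ sufficiently large the following holds. Let $\max(\delta_1,\frac k2-1)<\sigma<\frac k2$ and $0<\kappa<1$. Then
\[
\det(1-\cL(\sigma+it,\tau))\to1\qquad\text{as }t\to+\infty,
\]
uniformly for $\tau$ in a compact subset of $\{\Re\tau>\tau_0\}$ with $\Im\tau\le-t^{-1+\kappa}$.
\end{lemma}

\begin{proof}
On the line $s=\sigma+it$ the function $W$ is bounded. Introduce the norm
\[
\|f\|_t:=\max\Big(\sup_{B(4R)}|f|,\ e^{-t}\sup_{B_\C(4R)}|f|\Big),
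\]
and suppose $\|f\|_t\le1$. By \eqref{eq:two}, $f$ is bounded by a constant within distance $1/t$ of $B(2R)$. Cauchy's estimate gives $\|f\|_{C^{2k+2}(B(2R))}\le Ct^{2k+2}$. Now \eqref{eq:real}, \eqref{eq:complex}, and \eqref{eq:two} imply
\[
|K_j(s)f(x)|\le CW(s)\,t^Ce^{C_1t|\Im x|}\qquad\text{for }|x|\le3r/4,
\]
where $C_1$ is independent of $\sigma$.

Choose $\tau_0$ so that $4RC_1e^{-\tau_0}\le1/2$. For $x\in B_\C(4R)$ we have $|\Im(e^{-\tau}x)|\le4Re^{-\tau_0}$. For real $x$ this improves to $4Re^{-\tau_0}|\Im\tau|$. Since $|e^{-s\tau}|\le e^{-t|\Im\tau|}$, we conclude that
\[
\|\cL_jf\|_t\le Ct^Ce^{-t|\Im\tau|/2}\|f\|_t .
\]

An eigenfunction of $\cL$ with non-zero eigenvalue is bounded. Hence all eigenvalues have modulus at most $Ct^Ce^{-t^\kappa}$. By \eqref{eq:singular} and Weyl's inequality, the $l$-th eigenvalue also has modulus at most $C\exp(Ct-c'l^{1/n})$. Use the first bound for $l\le C't^n$, with $C'$ large, and the second for the remaining $l$. The sum of the moduli tends to zero, so the determinant tends to one.
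\end{proof}

\section{Averages of the Zeta Function}\label{sec:averages}

Fix $\tau_0$ as in the previous section, and a compact interval $I_0\subset(\tau_0,\infty)$. Constants may depend on $I_0$. For real $\tau$ and $\sigma>\delta_1$, put
\[
\cN_\tau(\sigma,T):=\#\{s:\ Z(s,\tau)=0,\ \Re s>\sigma,\ T/3<\Im s<4T\},\qquad T\ge3.
\]
By Rouch\'e's theorem this is lower semicontinuous in $\tau$.

\subsection{Counting zeros}
Choose $\chi\in C_c^\infty((\frac12,3);[0,1])$ equal to one on $[\frac34,\frac52]$. Define
\[
\phi_T(s):=\frac1{\sqrt{\pi T}}\int_T^{2T}e^{(s-iu)^2/T}\,du,\qquad
\psi_T(t):=\chi(t/T)\,\phi_T(it).
\]
Then $0\le\psi_T\le1$, and $\psi_T\ge1/3$ on $[T,2T]$ for large $T$. For bounded $z$ with $\Re z>\delta_1$, and for large $T$, consider the plurisubharmonic function
\[
\Phi_T(z,\tau):=\int\psi_T(t)\log|Z(z+it,\tau)|\,dt .
\]

\begin{lemma}\label{lem:green}
Uniformly for $\tau\in I_0$ and $z$ in a compact subset of $\{\Re z>\delta_1\}$,
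\[
\Phi_T(z,\tau)=(2\pi+o(1))\sum_{Z(s,\tau)=0}(\Re s-\Re z)_+\,\psi_T(\Im s-\Im z)+O(T).
\]
The same formula holds with $Z_0$ in place of $Z(\cdot,\tau)$.
\end{lemma}

\begin{proof}
Put $v(x,t):=\log|Z(z+x+it,\tau)|$ and $\mathcal R:=[0,k+2]\times[T/2,3T]$. Apply Jensen's formula in discs centred on $\Re s=k+1$, using parts (2) and (3) of Lemma~\ref{lem:zeta}. It shows that $\|v\|_{L^1(\mathcal R)}$ and the number of zeros in $\mathcal R$ are $O(T^C)$.

Since $\phi_T$ is real on the imaginary axis, the function
\[
H(x,t):=\int_0^x\Re\phi_T(x'+it)\,dx'
\]
is the real part of a primitive of $\phi_T$. It is harmonic and vanishes on $x=0$. Let $\chi_1$ be smooth, equal to one for $x\le k+1$, and zero for $x\ge k+2$. Apply Green's identity to $v$ and
\[
\mathbf 1_{x>0}\,\chi_1(x)\chi(t/T)H(x,t).
\]
The Laplacian of this function has three parts. The first is the measure $\psi_T(t)\,dt$ on $x=0$, which contributes $\Phi_T$. The second contains derivatives of $\chi$. It is $O(T^{-\infty})$ by the decay of the Gaussian. The third contains derivatives of $\chi_1$. It is bounded and supported where $v$ is bounded, so it contributes $O(T)$. Therefore
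\[
\Phi_T(z,\tau)=2\pi\sum\chi(t/T)H(x,t)+O(T),
\]
with the sum over zeros $z+x+it$ having $x>0$.

For bounded $x$, separating the cases $|u|\le T^{3/4}$ and $|u|>T^{3/4}$ gives
\[
\Re e^{(x+iu)^2/T}=(1+o(1))e^{-u^2/T}+O(T^{-\infty}).
\]
Thus $\chi(t/T)H(x,t)=(1+o(1))\,x\,\psi_T(t)+O(T^{-\infty})$, and the formula follows. The function $Z_0$ satisfies the same bounds as $Z(\cdot,\tau)$, so the proof applies to it as well.
\end{proof}

\subsection{A holomorphic disc}
The next lemma carries a bound on the number of resonances from real parameters to complex ones. Its conclusion does not involve the size of $Z$ at the remaining real parameters.

\begin{lemma}\label{lem:disc}
Fix $\delta_1<\sigma<k/2$ and $0<\eta<1$. There is $C$ such that the following holds for large $T$. Let $D$ be an open half-disc, with diameter $I\subset I_0$, on which $\Im\tau\le1/(4T)$. Let $M\ge T$ and
\[
E:=\{\tau\in I:\ \cN_\tau(\sigma,T)\le M\}.
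\]
If the harmonic measure of $\partial D\setminus E$ at $\tau_*\in D$ is at most $\eta/(k+1)$, then
\[
\Phi_T(\sigma+2\eta,\tau_*)\le CM .
\]
\end{lemma}

\begin{proof}
Let $h(\tau)$ be the harmonic measure of $\partial D\setminus E$ at $\tau$. Choose $\zeta$ holomorphic on $D$ with $\Re\zeta=(k+1)h$ and $\zeta(\tau_*)$ real. Put
\[
a:=\frac{\eta}{(k+1)^2},\qquad g:=\frac{\zeta}{1+a\zeta}.
\]
Then $|g|\le1/a$ and $0\le g(\tau_*)\le\eta$. Also
\[
\Re g\ge\frac{\Re\zeta}{1+a\Re\zeta}\ge\Re\zeta-\eta .
\]
The holomorphic function $z:=\sigma+2\eta+g-g(\tau_*)$ therefore satisfies
\[
z(\tau_*)=\sigma+2\eta,\qquad \Re z\ge\sigma+(k+1)h .
\]
It takes values in a compact set depending only on $\sigma$, $\eta$, and $k$.

The function $\tau\mapsto\Phi_T(z(\tau),\tau)$ is subharmonic and bounded above on $D$. Transfer it to the unit disc by a conformal map sending $\tau_*$ to $0$. Along almost every radius ending outside $E$ we have $h\to1$, so every cluster value of $z$ has real part at least $k+1$. By upper semicontinuity and Lemma~\ref{lem:zeta}(2), the upper limit of our function there is at most $CT$. Along a radius ending in $E$, every cluster value of $z$ has real part at least $\sigma$. By Lemma~\ref{lem:green}, the upper limit is at most $C(M+T)$. The submean inequality and Fatou's lemma complete the proof.
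\end{proof}

\begin{proposition}\label{prop:proportion}
Let $\max(\delta_1,\frac k2-1)<\sigma<\frac k2$ and $0<\kappa<1$. There are $c,p>0$ such that, for all large $T$, the open set
\[
G_T:=\{\tau:\ \cN_\tau(\sigma,T)>c\,T^{k+1}\}
\]
satisfies $|G_T\cap I|\ge p|I|$ for every interval $I\subset I_0$ with $|I|\ge T^{-1+\kappa}$.
\end{proposition}

\begin{proof}
Put $\eta:=(\frac k2-\sigma)/3$, so that $\sigma+2\eta=\frac k2-\eta$. Let $D$ be the half-disc below $I$. Let $\tau_*$ lie at distance $c_0|I|$ below the midpoint of $I$. Choose the constant $c_0$ so small that the circular arc has harmonic measure at most $\eta/(2k+2)$ at $\tau_*$.

By Lemma~\ref{lem:damping} with exponent $\kappa/2$, the determinant factor in $Z(\frac k2-\eta+it,\tau_*)$ tends to one uniformly on the support of $\psi_T$. On the same line $\log|Z_1|$ is bounded. Lemma~\ref{lem:green} for $Z_0$ and Weyl's law give
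\begin{equation}\label{eq:centre}
\Phi_T(\tfrac k2-\eta,\tau_*)\ge c_1T^{k+1},
\end{equation}
with $c_1>0$ independent of $I$.

The harmonic measure on $I$ is dominated by that of the lower half-plane, so its density is at most $1/(\pi c_0|I|)$. Set $p:=\pi c_0\eta/(2k+2)$. If $|G_T\cap I|<p|I|$, then Lemma~\ref{lem:disc} applies with $M=cT^{k+1}$. It bounds the left-hand side of \eqref{eq:centre} by $CcT^{k+1}$. This is a contradiction when $c<c_1/C$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:family}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}(1)]
Fix $\sigma$ as in Proposition~\ref{prop:proportion}, and an integer $T_0$. Consider the parameters in $I_0$ which lie outside $G_T$ for every integer $T\ge T_0$. This set has relative measure at most $1-p$ in every subinterval of $I_0$. By Lebesgue's density theorem it is null. Thus almost every $\tau\in I_0$ satisfies $N_\tau(\sigma,4T)>cT^{k+1}$ for arbitrarily large $T$. Now take a sequence $\sigma\uparrow k/2$, and exhaust $(\tau_0,\infty)$ by compact intervals.
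\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}(2)]
Put $\vartheta:=(1+6\kappa)/(1-\kappa)$, where $\kappa>0$ is so small that
\[
\kappa<\min\big(\tfrac12,\ \tfrac\ve2,\ \tfrac k2-\delta_1\big),\qquad
\frac{k+1}{\vartheta}>k+1+\kappa-\ve .
\]
By Lemma~\ref{lem:zeta}(1), choose $\tau_\ve$ such that $k<\delta_\tau<k+\kappa$ for $\tau>\tau_\ve$. Fix
\[
\tfrac k2-\kappa<\sigma_0<\sigma_1<\sigma_2<\tfrac k2 .
\]

\emph{A uniform upper bound.} By \eqref{eq:upper}, the supremum over $T\ge3$ of $T^{-k-1-\kappa}\cN_\tau(\sigma_0,T)$ is finite for every $\tau>\tau_\ve$. It is lower semicontinuous in $\tau$. By Baire's theorem, any given open subinterval of $(\tau_\ve,\infty)$ contains a compact interval $I_0$ of positive length on which this supremum is bounded. Choose a compact interval $I_1$ of positive length in the interior of $I_0$. Define the subharmonic function
\[
\Psi_T(\tau):=\sum_{i=-2}^{2}\Phi_{2^iT}(\sigma_1,\tau).
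\]
There are $c_2,C_2>0$ such that, for large $T$,
\begin{equation}\label{eq:ceiling}
\Psi_T(\tau)\le M_T:=C_2T^{k+1+\kappa}\qquad\text{when }\tau\in\C,\ \dist(\tau,I_1)\le c_2/T .
\end{equation}
For real $\tau$ this follows from Lemma~\ref{lem:green}. For non-real $\tau$, use Lemma~\ref{lem:disc} with $\sigma=\sigma_0$ and $2\eta=\sigma_1-\sigma_0$. Take the half-disc of radius $1/(16T)$ centred at $\Re\tau$ which contains $\tau$. With $M$ a large multiple of $T^{k+1+\kappa}$, the set $E$ is the whole diameter. The arc has sufficiently small harmonic measure when $c_2$ is small.

Let $G_T$ and $p$ be given by Proposition~\ref{prop:proportion} with $\sigma=\sigma_2$. The sum of the five weights $\psi_{2^iT}$ is at least $1/3$ on $[T/4,8T]$. Lemma~\ref{lem:green} therefore gives $c_3>0$ such that
\begin{equation}\label{eq:floor}
\Psi_T\ge c_3T^{k+1}\qquad\text{on }G_T\cap I_0 .
\end{equation}

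\emph{A Cantor set of parameters.} Let $l_0$ be a sufficiently small power of two. Let $l_{j+1}$ be the largest power of two not exceeding $l_j^{\vartheta}$. Define $T_j$ by $l_j=T_j^{-1+\kappa}$. Then
\[
l_{j+1}\le T_j^{-1-6\kappa},\qquad T_j^\vartheta\le T_{j+1}\le CT_j^{\vartheta}.
\]
Start with a closed dyadic interval of length $l_0$ in $I_1$, and give it mass one. In each interval of generation $j$, keep those closed dyadic subintervals of length $l_{j+1}$ which meet $G_{T_j}$. Divide the mass equally among them. By Proposition~\ref{prop:proportion}, at least a proportion $p$ of the subintervals is kept.

Let $\mu$ be the limiting probability measure. An interval of generation $j$ receives mass at most $p^{-j}l_j/l_0$. If an interval $I$ satisfies $l_{j+1}\le|I|<l_j$, then $\mu(I)\le Cp^{-j}|I|$. Since $l_j$ decreases doubly exponentially, we obtain
\begin{equation}\label{eq:frostman}
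\mu(I)\le C_\alpha|I|^\alpha\qquad\text{for every interval $I$ and every }0<\alpha<1.
\end{equation}
In particular, any set of full $\mu$-measure has Hausdorff dimension one.

\emph{The lower bound on this set.} Write $T=T_j$, $l=l_{j+1}$, and $a=T^{-1-4\kappa}$. Let $\overline\Psi_T(\tau)$ be the average of $\Psi_T$ over the disc of radius $a$ about $\tau$. Each $\tau\in\supp\mu$ lies within $l$ of a point $\tau'\in G_T\cap I_1$. By \eqref{eq:ceiling}, the function $M_T-\Psi_T$ is non-negative and superharmonic on the disc of radius $a+l$ about $\tau'$. Hence
\[
M_T-\overline\Psi_T(\tau)\le(1+l/a)^2\,\big(M_T-\Psi_T(\tau')\big).
\]
Since $l/a\le T^{-2\kappa}$, inequality \eqref{eq:floor} yields
\begin{equation}\label{eq:smoothed}
\overline\Psi_T\ge c_3T^{k+1}-CT^{k+1-\kappa}\qquad\text{on }\supp\mu .
\end{equation}

It remains to remove the average. Let $\nu=\frac1{2\pi}\Delta\Psi_T$ be the Riesz measure. By Jensen's formula, \eqref{eq:ceiling}, and \eqref{eq:floor}, a disc of radius $c_2/(2T)$ centred in $G_T\cap I_1$ has $\nu$-mass at most $CM_T$. The $a$-neighbourhood of $\supp\mu$ is covered by $O(T)$ such discs. Jensen's formula also gives
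\[
0\le\overline\Psi_T(\tau)-\Psi_T(\tau)\le\int\log^+\frac a{|\tau-w|}\,d\nu(w).
\]
Integrate with respect to $\mu$, and use \eqref{eq:frostman} with $\alpha=(1+2\kappa)/(1+4\kappa)$. This gives
\[
\int(\overline\Psi_T-\Psi_T)\,d\mu\le CTM_T\,a^\alpha\le CT^{k+1-\kappa}.
\]
The series $\sum_jT_j^{-\kappa}$ converges. By Markov's inequality, the Borel--Cantelli lemma, and \eqref{eq:smoothed}, for $\mu$-almost every $\tau$ we have
\[
\Psi_{T_j}(\tau)\ge\tfrac12c_3T_j^{k+1}\qquad\text{for all large }j.
\]

Fix such a $\tau$. Lemma~\ref{lem:green} gives $N_\tau(\sigma_1,16T_j)\ge cT_j^{k+1}$. Since $2(\delta_\tau-\frac k2-\kappa)<k$, the density bound \eqref{eq:density} gives $N_\tau(\frac k2+\kappa,16T_j)=o(T_j^{k+1})$. So at least $c'T_j^{k+1}$ resonances below height $16T_j$ satisfy $|\Re s-\frac k2|\le\kappa$. They lie in the strip of \eqref{eq:main}.

For any large $T$, choose $j$ with $16T_j\le T<16T_{j+1}$. Then
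\[
c'T_j^{k+1}\ge c''T^{(k+1)/\vartheta}\ge T^{1+\delta_\tau-\ve}.
\]
This is the lower bound in \eqref{eq:main}. The upper bound is \eqref{eq:upper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Closed oriented hyperbolic manifolds exist in every dimension $k+1\ge2$. Take for $\Gamma_1$ a Zariski dense Schottky group whose defining balls are so small that $\delta_1<1/2$. Then every $\Gamma_\tau$ is Zariski dense, and Theorem~\ref{thm:family}(2) applies.
\end{proof}

\section{Proof of Theorem~\ref{thm:surfaces}}\label{sec:surfaces}

For a convex cocompact surface, $Z$ is entire of order at most two \cite{GLZ}. Hadamard's theorem gives $(Z'/Z)''(z)=2\sum_s(z-s)^{-3}$, with the sum over the zeros of $Z$. Laplace inversion then gives the trace formula of \cite{GZ} in the form
\begin{equation}\label{eq:poisson}
\sum_\gamma\sum_{m\ge1}\frac{\ell_\gamma\,\varphi(m\ell_\gamma)}{1-e^{-m\ell_\gamma}}
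=\sum_{Z(s)=0}\widehat\varphi(s),\qquad
\widehat\varphi(s):=\int\varphi(u)e^{su}\,du,
\end{equation}
for $\varphi\in C_c^\infty((0,\infty))$.

\begin{proof}[Proof of Theorem~\ref{thm:surfaces}]
The numbers $2\cosh(m\ell_\gamma/2)=|\tr\gamma^m|$ are algebraic integers in a fixed totally real field. Their images under the non-identity embeddings lie in $[-2,2]$. By Minkowski's theorem, the field contains a non-zero algebraic integer $\alpha$ whose images under those embeddings have absolute values summing to at most $1/12$. Over $\mathbb Q$ take $\alpha=1$. The field trace of $\alpha|\tr\gamma^m|$ is an integer, so
\begin{equation}\label{eq:integers}
\dist\big(2\alpha\cosh(m\ell_\gamma/2),\mathbb Z\big)\le\tfrac16 .
\end{equation}

Choose $w\in C_c^\infty((-2,2);[0,1])$ equal to one on $[-1,1]$. For large $V$ put
\[
\varphi(u):=w(u-2\log V)\exp\big(4\pi i\alpha\cosh(u/2)\big).
\]
By \eqref{eq:integers}, the exponential has real part at least $1/2$ at every point of the length spectrum. By the prime geodesic theorem \cite{Lal}, the left-hand side of \eqref{eq:poisson} has real part at least $cV^{2\delta}$.

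We bound the terms on the right. If $\Re s\le-2$, three integrations by parts give $|\widehat\varphi(s)|\le CV^{-1}|s|^{-3}$. These zeros contribute $O(1)$ in total. For $s=x+it$ with $-2\le x\le1$, we have
\[
\widehat\varphi(s)=V^{2s}\int w(v)e^{xv}
\exp\Big(itv+2\pi i\alpha\big(Ve^{v/2}+V^{-1}e^{-v/2}\big)\Big)\,dv .
\]
If $|t|\ge C_0V$ with $C_0$ large, the phase is non-stationary, and $\widehat\varphi(s)=O(V^2|t|^{-6})$. These zeros also contribute $O(1)$. For all $t$, the second derivative of the phase has modulus at least $cV$. Van der Corput's lemma gives
\[
|\widehat\varphi(s)|\le CV^{2x-1/2}.
\]

By \eqref{eq:upper}, the zeros with $-2\le x\le\sigma$ and $|t|<C_0V$ contribute $O(V^{\delta+2\sigma+1/2})$. This is $o(V^{2\delta})$ because $\sigma<\frac\delta2-\frac14$. There are finitely many real zeros in $[-2,1]$, and finitely many zeros with $x>g$. All have $x\le\delta$, so they contribute $O(V^{2\delta-1/2})$. The remaining zeros are resonances, and they come in conjugate pairs. Therefore
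\[
cV^{2\delta}\le C\,N(\sigma,C_0V)\,V^{2g-1/2}+o(V^{2\delta}).
\]
Setting $T=C_0V$ proves the theorem.
\end{proof}

Groups as in Theorem~\ref{thm:surfaces} exist with $\delta$ arbitrarily close to one. Take a closed surface derived from a quaternion algebra, and the infinite cyclic cover dual to a non-separating simple closed geodesic. Let $\Gamma$ be the fundamental group of $m$ consecutive sheets. A test function supported on these sheets shows that the bottom of the spectrum of $\Gamma\backslash\Hy^2$ is $O(1/m)$. Once the bottom is below $1/4$, it equals $\delta(1-\delta)$ with $\delta>1/2$. Hence $\delta\to1$, and the exponent $2\delta-\frac12$ tends to $3/2$.

\end{document}
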